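# Conformal Spectrum of Rational Spin Chains using T-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low-energy spectrum of antiferromagnetic rational spin chains with fundamental sites and symmetry $\mathfrak{sl}_{r+1}$ ($r\ge2$), $\mathfrak{so}_{2r}$, $\mathfrak e_6$ or $\mathfrak e_7$ converges, with multiplicities, to that of the level-one Wess–Zumino–Witten model. The Fourier modes of the spin density converge to its Kac–Moody currents. No hypothesis on Bethe roots or on completeness is used.

## I. Introduction

Eigenvalues of the Bethe algebra obey functional relations that look alike for all simply-laced Lie algebras. For $\mathfrak{so}_{2r}$, Ekhammar and Volin [1], building on [2,3], reduced them to Wronskian equations on a pure spinor. They solved these equations for short chains, conjectured their completeness, and named the thermodynamic Bethe Ansatz (TBA) among their motivations. What one ultimately wants from such a description is the spectrum of a long chain and the field theory behind it. Completeness alone does not provide this, since one must still find all the low-lying solutions among exponentially many.

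The expected answer dates from the 1980s. On top of the bulk energy computed in [4], the chain should display the spectrum of the level-one Wess–Zumino–Witten (WZW) model [5]. Finite-size calculations support this [6,7]. They assume a pattern of Bethe roots or of zeros of T-functions, and they cannot exclude further states. The rigorous results known to us concern rank one: Bethe states with real roots [8], the six-vertex model [9], and high temperatures [10]. We know of no proof of the prediction for a nested rational chain.

In this paper we prove it. The main observation is that the two Fermi points lie a distance of order $\log L$ apart in the spectral parameter. The RTT relation then makes the two corresponding monodromy matrices commute up to $O(1/\log L)$, which splits the spin density into two chiral currents. This is a lattice counterpart of the chiral monodromy matrices of [12].

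To find which representations of the currents occur, we exchange space and time, in the spirit of [13]. This reduces the problem to a single eigenvalue of a chain with a real twist. We control it through complete positivity, as in the theory of matrix product states [14], and through the dilogarithm method of [7]. See [11] for a non-rigorous study of such mirror T-systems. We isolate it from the other eigenvalues with the difference oper that underlies the extended Q-system [2,15].

Section II states the result and recalls the T-system. Section III describes low-lying eigenvalues, and Section IV constructs the currents. Section V treats the twisted chain, and Section VI completes the proof. Two representation-theoretic statements are proved in the appendix.

## II. Rational spin chains

### A. The model and its scaling limit

Let $\mathfrak g$ be $\mathfrak{sl}_{r+1}$ ($r\ge2$), $\mathfrak{so}_{2r}$ ($r\ge4$), $\mathfrak e_6$ or $\mathfrak e_7$. It has rank $r$, Coxeter number $h\ge3$, weight and root lattices $\mathsf P\supset\mathsf Q$, and roots with $(\alpha,\alpha)=2$. We write $a^*$ for the dual node, $\mathsf I$ for the adjacency matrix, and $\mathsf C=2-\mathsf I$. Let $\theta$ be the positive unit vector with $\mathsf I\theta=2\cos(\pi/h)\theta$.

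Define matrices by $c(0)=0$, $c(1)=1$ and $c(n+1)+c(n-1)=\mathsf I\,c(n)$. Their entries are non-negative for $0\le n\le h$, and $c_{ab}(h-n)=c_{a^*b}(n)=-c_{ab}(h+n)$.

The Kirillov–Reshetikhin module $W_{a,s}(z)$ of the Yangian has highest weight $s\omega_a$ and Drinfeld roots $z+\frac i2(s+1-2j)$, $j=1,\dots,s$. We abbreviate $W_{a,s}=W_{a,s}(0)$. Fix a minuscule module $V_0=W_{a_0,1}$, and choose the origin of $z$ so that Drinfeld's generators $J(x)$ vanish on $V_0$. R-matrices fix the product of highest vectors. Our conventions give $R(z)=(z+iP)/(z+i)$ for the vector representation of $\mathfrak{sl}_{r+1}$.

Each site carries $W=\bigotimes_{b\in\mathcal P}W_{b,1}$, where $\mathcal P$ is any non-empty list of nodes. Put $\omega_W=\sum_{\mathcal P}\omega_b$ and $\theta_W=\sum_{\mathcal P}\theta_b$. The periodic Hamiltonian is
$$H=\sum_{j=1}^L\mathsf h_{j,j+1},\qquad \mathsf h=i\,\partial_z\big(PR_{W,W}(z)\big)\big|_{z=0}.$$
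For vector sites, $\mathsf h=P-1$ for $\mathfrak{sl}_{r+1}$ and $\mathsf h=P-1-P^{t_1}/(r-1)$ for $\mathfrak{so}_{2r}$. With $\psi=\Gamma'/\Gamma$, set
$$e_0=\frac2h\sum_{b,b'\in\mathcal P}\sum_{n=1}^{2h}c_{bb'}(n)\,\psi\Big(\frac{n+1}{2h}\Big),\qquad \hat H=\frac{hL}{4\pi^2}(H-Le_0),\qquad \rho_n(x)=\sum_{j=1}^Le^{-2\pi inj/L}x_j ,$$
where $x\in\mathfrak g$. Let $\Pi_M$ project on the eigenvectors with $\hat H\le M$.

Denote by $\mathsf L_K(\lambda)$ the integrable $\hat{\mathfrak g}$-modules of level $K$. At level one they are labelled by $\mathsf P/\mathsf Q$. For $\nu\in\mathsf P/\mathsf Q$, the WZW space
$$\mathcal H_\nu=\bigoplus_{\lambda\in\mathsf P/\mathsf Q}\mathsf L_1(\lambda)\otimes\mathsf L_1(\nu-\lambda)$$
carries currents $J_n,\bar J_n$ and Sugawara operators $L_0,\bar L_0$.

**Theorem 1.** *Let $L\to\infty$ with $L\omega_W\equiv\nu$ mod $\mathsf Q$. Then*
$$\boxed{\ \hat H\to L_0+\bar L_0-\frac r{12},\qquad \rho_n(x)\to J_n(x)+\bar J_{-n}(x)\qquad\text{on }\mathcal H_\nu .\ }$$
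*Precisely, let $M$ not be an eigenvalue of the limit Hamiltonian. For large $L$ there are unitary maps from the range of $\Pi_M$ onto the corresponding subspace of $\mathcal H_\nu$, under which the compressions of these operators converge.*

**Corollary 1.1.** *If $L\omega_W\in\mathsf Q$ and $L$ is large, the ground state is unique, and*
$$E_0=Le_0-\frac{\pi^2r}{3hL}+o(1/L),\qquad E_1-E_0=\frac{4\pi^2}{hL}\big(x_1+o(1)\big).$$
*Here $x_1=r/(r+1)$ for $\mathfrak{sl}_{r+1}$ and $x_1=1$ otherwise.*

### B. Input from representation theory

We use the following known facts. Several were first proved for quantum loop algebras; see [21] for Yangians. We write $f^\pm(z)=f(z\pm\frac i2)$, $\bar f(z)=\overline{f(\bar z)}$ and $D_{ab}(z)=\prod_{n=1}^{h-1}(z+\frac{in}2)^{c_{ab}(n)}$.

- **(Y1)** [16] For irreducible $V,U$, the matrix $R_{V,U}(z)$ is rational and $\mathfrak g$-invariant, and it tends to $1$ at infinity. It obeys the Yang–Baxter equation and is the flip of $R_{U,V}(-z)^{-1}$. It is regular and invertible when $V(z)\otimes U$ is irreducible. Up to scalars, it is compatible with tensor products and subquotients. For fundamental $V$, its entries generate $\operatorname{End}U$ as $z$ varies.
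- **(Y2)** [17] A tensor product of modules $W_{a_j,s_j}(z_j)$ is irreducible if $|\operatorname{Im}(z_j-z_k)|<1+\frac12|s_j-s_k|$ for all $j,k$.
- **(Y3)** [18,19,22] The composition factors of $W_{a,s}^+\otimes W_{a,s}^-$ are $W_{a,s+1}\otimes W_{a,s-1}$ and $\bigotimes_{b\sim a}W_{b,s}$. In the resulting relation between transfer matrices, each factor $W_{a,1}$ of the chain multiplies the second term by $(z-\frac{is}2)/(z+\frac{is}2)$. The dimension of $W_{a,s}$ grows polynomially in $s$, and $W_{a_0,s}$ is irreducible over $\mathfrak g$.
- **(Y4)** [19,20] R-matrices of two fundamental modules have poles only at $-im/2$ with $2\le m\le h$. Let $V=W_{a,s}$, $U=W_{b,1}$, $V^*=W_{a^*,s}$ and $U^*=W_{b^*,1}$. Then $R_{V^*,U}(z-\frac{ih}2)$ and $R_{V,U^*}(z-\frac{ih}2)$ are the two partial transposes of
$$\frac{\bar D_{ab}(z-is/2)}{D_{a^*b}(z+i(s-h)/2)}\,R_{V,U}(z)^{-1}.$$

**Lemma 2.** *The modules $W_{a,s}$ have scalar products for which all their R-matrices are unitary at real $z$. The denominator of $R_{W_{a,s},W_{b,1}}(z)$ divides $D_{ab}(z+\frac{is}2)$.*

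The proof is in the appendix.

### C. Dressed T-functions

As in [1], we absorb the Drinfeld polynomials into dressing factors. With $\Gamma_h(y)=h^{y/h}\Gamma(y/h)$, set
$$\sigma_{ab}(z)=e^{i\pi(\omega_a,\omega_b)/2}\prod_{n=1}^{2h}\Gamma_h(\tfrac n2-iz)^{-c_{ab}(n)},\qquad \sigma_a=\prod_{b\in\mathcal P}\sigma_{ab},\qquad B_a=\sigma_a/\bar\sigma_a .$$
The function $\sigma_{ab}$ has order $c_{ab}(n)$ at $-in/2$ for $n\ge1$. It behaves as $z^{(\omega_a,\omega_b)}$ away from the negative imaginary axis, and
$$\sigma_{ab}^+\sigma_{ab}^-=z^{\delta_{ab}}\prod_{a'\sim a}\sigma_{a'b},\qquad \sigma_{ab}(z)\,\sigma_{a^*b}(z+\tfrac{ih}2)=D_{ab}(z).$$

For $V=W_{a,s}$ and a real Cartan element $\mu$, define
$$\hat R=\frac{\sigma_a(z+is/2)}{\bar\sigma_a(z-is/2)}R_{V,W},\qquad T_V=\hat R_{0L}\cdots\hat R_{01},\qquad \tau_{a,s}=\operatorname{Tr}_Ve^\mu T_V .$$
We put $\tau_a=\tau_{a,1}$ and extend the definitions multiplicatively to $V=W$ and $V=W^*$.

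By Lemma 2, $\hat R$ is holomorphic for $-\frac h2-1<\operatorname{Im}z<1$ and unitary for real $z$. It satisfies (Y4) without the scalar factor. Therefore
$$\tau_{a,s}^+\tau_{a,s}^-=\tau_{a,s+1}\tau_{a,s-1}+\prod_{b\sim a}\tau_{b,s},\qquad\tau_{a,0}=B_a^L,\tag{1}$$
$$\tau_{a^*,s}(z-\tfrac{ih}2)=\operatorname{Tr}_Ve^{-\mu}T_V(z)^{-1}.\tag{2}$$
For $\mu=0$ these commuting operators are normal, and $H-Le_0=i\partial_z\log\tau_W|_{z=0}$. The same formula defines the twisted Hamiltonian $H(\mu)$.

We also use the coordinate $\xi=\frac{2\pi}hz+\frac{i\pi}2$, and write $\tau[\xi]$ for $\tau(z)$. The *strip* is $|\operatorname{Im}\xi|\le\pi/2$, and the *narrow strip* is $|\operatorname{Im}\xi|\le\pi/h$. Unitarity, (2) and the maximum principle give
$$\|\tau_{a,s}\|\le\chi_{a,s}:=\operatorname{Tr}_{W_{a,s}}e^\mu\qquad\text{in the strip.}\tag{3}$$

The function $B_a$ is a Blaschke product in $e^\xi$, with $\sum_{b\in\mathcal P}c_{ab}(n)$ zeros at $\xi=\frac{i\pi}2-\frac{i\pi n}h$ for $0<n<h$. It obeys $B_a^+B_a^-=\prod_{b\sim a}B_b$. It tends to $1$ at $+\infty$ and to $e^{2\pi i(\omega_a,\omega_W)}$ at $-\infty$. Diagonalising $\mathsf I$ gives
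$$\log|B_a[x]|\sim-\frac{h\,\theta_a\theta_W}{\sin(\pi/h)}\,e^{-|x|},\qquad x\to\pm\infty.\tag{4}$$
So $B_a^L$ is negligible in the *bulk*, between two *kinks* at $\operatorname{Re}\xi=\pm\log L$.

## III. Low-lying eigenvalues

In this section $\mu$ is fixed, possibly zero, and $\tau_{a,s}$ denotes any joint eigenvalue. Constants $c,C>0$ depend neither on $L$ nor on the eigenvalue.

Write (1) at $s=1$ as $\tau_a^+\tau_a^-=(1+y_a)\prod_{b\sim a}\tau_b$. By (3),
$$|y_a|\le C\exp(-cLe^{-|\operatorname{Re}\xi|})\prod_{b\sim a}|\tau_b|^{-1}\qquad\text{for }|\operatorname{Im}\xi|\le\tfrac\pi2-\tfrac\pi{2h}.\tag{5}$$
The recursion for $c(n)$ gives
$$\tau_a[\xi+\tfrac{i\pi}2]\,\tau_{a^*}[\xi-\tfrac{i\pi}2]=\prod_b\prod_{n=1}^{h-1}\big(1+y_b[\xi+\tfrac{i\pi}2-\tfrac{i\pi n}h]\big)^{c_{ab}(n)}.\tag{6}$$

The functions $v_a[\xi]=-\log|\tau_a[\xi]\,\tau_{a^*}[\bar\xi]|$ are superharmonic and bounded below in the strip. Let $g$ be the Poisson integral of the boundary values of $\max_a(-v_a)_+$. Then $0\le g\le C$ and $v_a+g\ge0$.

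We call an eigenvalue *regular at $x$* if $1/C\le|\tau_a|\le C$ for all $a$, $|\operatorname{Re}\xi-x|\le1$ and $|\operatorname{Im}\xi|\le\frac\pi2+\frac\pi{2h}$.

**Lemma 3.** *There is $\eta>0$ with the following property. Let $\Lambda=Le^{-|x_0|}\ge1/\eta$, let $b$ be any node, and put $\iota=\inf_{|x-x_0|\le1}(v_b[x])_+$. Then*
$$g[x_0]\le C/\Lambda+C\sqrt{\iota/\Lambda},$$
*and the eigenvalue is regular at every $x$ with $(\iota+1/\Lambda)e^{|x-x_0|}\le\eta$.*

*Proof.* Put $G=g[x_0]$, $\varepsilon_a=\inf_{|x-x_0|\le1}(v_a+g)$ and $\varepsilon=\max_a\varepsilon_a$. The Riesz representation gives a Harnack bound: in any smaller strip, the integral of $v_a+g$ over a horizontal unit segment at distance $k$ from $x_0$ is at most $C\varepsilon_ae^k$. Indeed, Poisson kernels and Green functions satisfy this bound.

With $w=\Lambda e^{-k}$, (5) gives $\min(1,|y_a|)\le Ce^{-cw}+C\sum_{a'}(v_{a'}+g)/w$. By (6), the integral of $g$ over a boundary unit segment at distance $k$ is then at most $C\min(1,e^{-cw}+\varepsilon e^{2k}/\Lambda)$. Summing against $e^{-k}$, we get
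$$G\le C/\Lambda+C\sqrt{\varepsilon/\Lambda}.$$

Suppose $\varepsilon_a\le c\Lambda$. At some real point within distance $1$ of $x_0$ we have $v_a^++v_a^-\le C\varepsilon_a$. There (1) gives $\sum_{a'\sim a}v_{a'}\le C\varepsilon_a+Ce^{-c\Lambda}$. Hence $\varepsilon_{a'}\le C(\varepsilon_a+G+1/\Lambda)$ for $a'\sim a$.

The diagram is connected. So for $\iota\le c\Lambda$ we obtain $\varepsilon\le C(\iota+G+1/\Lambda)$, and thus $\varepsilon+G\le C(\iota+1/\Lambda)$. This proves the first claim, which is trivial for $\iota>c\Lambda$.

Now let $x$ be as in the second claim. A zero near $x$ in a smaller strip would contribute a fixed amount to the integrals above. So for small $\eta$ there is none, and $|v_a|\le1$ for $|\operatorname{Im}\xi|\le\frac\pi2-\frac\pi{4h}$. With (3), this bounds $|\tau_a|$ on both sides. Since $h\ge3$, the relation $\tau_a^\pm=(1+y_a)\prod\tau_b/\tau_a^\mp$ extends the bounds to the required region. ∎

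**Lemma 4.** *Let the eigenvalue be regular on $[-X,X]$, with $X$ and $Le^{-X}$ large. For $|\operatorname{Re}\xi|\le X$ and $|\operatorname{Im}\xi|\le\frac\pi2+\frac\pi{2h}$,*
$$\tau_a[\xi]=\zeta_a\exp\Big(-\frac{2\pi\theta_a}{L\theta_W}(p_+e^\xi+p_-e^{-\xi})+O(e^{2|\operatorname{Re}\xi|-2X})\Big).\tag{7}$$
*Here $|p_\pm|\le CLe^{-X}$, and the $\zeta_a$ lie in a fixed finite set of roots of unity. For $\mu=0$ the $p_\pm$ can be taken real.*

*Proof.* Since $\mathsf C$ is invertible, we can choose $\zeta_a$ and branches $l_a=\log(\tau_a/\zeta_a)$ such that
$$l^++l^--\mathsf I\,l=\log(1+y)=O(e^{3|\operatorname{Re}\xi|-3X}).\tag{8}$$
As in (6), the functions $l_a[\log w]$ and $-l_{a^*}[\log(-w)]$ agree to the same accuracy where both are defined. Glue them by a partition of unity in $\arg w$ to a function on the annulus $|\log|w||<X+1$.

Subtract the Cauchy transforms of its $\bar\partial$-derivative over $|w|>1$ and, in the variable $1/w$, over $|w|<1$. In the variables $w^{\pm1}e^{-X}$, each transform is bounded and is affine up to a quadratic error. The remainder is holomorphic with bounded real part, so its $n$-th Laurent coefficient is $O(e^{-|n|(X+1)})$ for $n\ne0$. Thus
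$$l=k_0+k_+e^\xi+k_-e^{-\xi}+O(e^{2|\operatorname{Re}\xi|-2X}),\qquad k_\pm=O(e^{-X}).$$
Inserting this in (8) at $\xi=0,\pm1$ gives $k_0=0$ and $k_\pm\propto\theta$, up to $O(e^{-2X})$. For $\mu=0$, (2) gives $\tau_a[\xi]=\overline{\tau_{a^*}[\bar\xi]}$, which implies the last claim. ∎

We compare two notions of energy. One is the eigenvalue $\Delta$ of $\hat H(\mu)$. The other is $\tilde\Delta=\frac L{4\pi}v_W[0]$, where $v_W=\sum_{\mathcal P}v_b$. If $\mu=0$ or $W\cong W^*$, then $|\tau_W[0]|=e^{-2\pi\tilde\Delta/L}$.

**Lemma 5.** *For large $L$, every eigenvalue satisfies*
$$\tilde\Delta\ge-C,\qquad c\min(L,\tilde\Delta)-C\le\operatorname{Re}\Delta\le C(\tilde\Delta_++1).\tag{9}$$
*If $\tilde\Delta\le M$, then (7) holds with $X=\log L-C_M$. In this case $\Delta=p_++p_-+O(1/L)$ and $\tilde\Delta=\operatorname{Re}\Delta+O(1/L)$.*

*Proof.* By (2), $\tau_W(z)\tau_{W^*}(z-\frac{ih}2)$ is the auxiliary trace of the map $Y\mapsto e^\mu T_WYT_W^{-1}e^{-\mu}$ on $\operatorname{End}W$. This map fixes $Y=1$. Since $R_{W,W}(0)=P$, each site acts as $O(z)$ on $\operatorname{End}W/\mathbb C1$. The product is therefore $1+O((C|z|)^L)$.

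Hence $v_W$ is harmonic in a fixed half-disc around the boundary point $z=0$, with boundary values $O(|z|^22^{-L})$. Its inward derivative at $z=0$ is a positive multiple of $\operatorname{Re}\Delta/L$.

Let $g_W\le Cg$ be the Poisson integral of $(-v_W)_+$, and let $\iota=\inf_{[-1,1]}(v_W)_+$. Lemma 3 and $v_b\le v_W+Cg$ give $g[0]\le C/L+C\sqrt{\iota/L}$. In particular $\tilde\Delta\ge-C$.

Apply the Hopf lemma and the boundary Harnack inequality to the non-negative functions $v_W+g_W$ and $g_W$. They give
$$c\iota-C/L\le\operatorname{Re}\Delta/L\le C(\iota+1/L).$$
If $\iota$ is small, there are no zeros near $\xi=0$, and so $v_W[0]\le C(\iota+1/L)$. This proves (9). The remaining claims follow from Lemmas 3 and 4. ∎

## IV. Currents from the RTT relation

### A. Chiral splitting

Now $\mu=0$. The operator $\mathcal U=\tau_W(0)$ is the shift by one site, up to a phase. On the range of $\Pi_M$, let $\zeta$ and $P_\pm$ be the operators with eigenvalues $\prod_{\mathcal P}\zeta_b$ and $p_\pm$. For small fixed $\delta$, let $z_\pm$ be the real points where $e^{\pm\operatorname{Re}\xi}=\delta L$. By (7), on this range and for large $L$,
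$$\mathcal U=\zeta\Big(1-\frac{2\pi i}L(P_+-P_-)+O(L^{-2})\Big),\qquad \tau_W(z_\pm)=\zeta\big(1\mp2\pi i\delta P_\pm+O(\delta^2)\big).\tag{10}$$

For real $z,z'$, the monodromy matrices in $R_{12}T_1(z)T_2(z')=T_2(z')T_1(z)R_{12}$ are unitary, and $R_{12}=1+O(1/|z-z'|)$. Hence, uniformly in $L$,
$$\boxed{\ \|[T_1(z),T_2(z')]\|=\|[T_1(z)^\dagger,T_2(z')]\|\le\frac C{|z-z'|}\ }\tag{11}$$

Let $A(z)=\operatorname{Tr}_W\big(x\,T_W(z)\big)$ for $x\in\mathfrak g$, so that $A(0)=x_1\mathcal U$. Differentiating the commutativity of twisted transfer matrices gives $[\mathcal U,A(z)]=[\tau_W(z),A(0)]$. Its Fourier components are
$$[\tau_W(z),\rho_n(x)]=L(1-e^{-2\pi in/L})A_n(z),\qquad A_n=\frac1L\sum_je^{-2\pi inj/L}\,\mathcal U^jA\,\mathcal U^{-j}.\tag{12}$$

**Lemma 6.** *Fix $M,n,x$. Uniformly in $L$, we have $\|\rho_n\Pi_M\|\le C$ and $\|(1-\Pi_{M'})\rho_n\Pi_M\|\le C/\sqrt{M'}$ for large $M'$. Moreover $X=\Pi_M\rho_n\Pi_M$ satisfies*
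$$\|[\hat H,[\hat H,X]]-n^2X\|\to0.$$

*Proof.* Let $n\ne0$. From $\mathcal UX=e^{2\pi in/L}X\mathcal U$ and (10), $X$ commutes with $\zeta$ for large $L$, and $[P_+-P_-,X]=-nX+O(\|X\|/L)$. By (10) and (12), $\|[P_\pm,X]\|\le C/\delta+C\delta\|X\|$. Taking $\delta$ small shows that $X$ is bounded.

By (11) and (12), $\|[\tau_W(z_-),[\tau_W(z_+),\rho_n]]\|\le C/|z_+-z_-|\to0$. Hence $\limsup\|[P_-,[P_+,X]]\|\le C\delta$ for every $\delta$. Since $(P_++P_-)$ and $(P_+-P_-)$ have adjoint actions whose squares differ by $4\operatorname{ad}P_+\operatorname{ad}P_-$, the last claim follows.

Next let $\rho=\sum_j\varphi(j/L)x_j$ with $x$ Hermitian and $\varphi$ smooth, real and periodic. Put $U=e^{i\rho}$ and $\hat H_+=\hat H+C\ge1$. Since $\mathsf h$ is $\mathfrak g$-invariant, $U$ conjugates each bond by a rotation of size $O(1/L)$. So $U^{\mp1}\hat H_+U^{\pm1}=\hat H_+\pm i[\hat H,\rho]+O(1)$. Positivity of both operators gives
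$$\pm i[\hat H,\rho]\le C\hat H_+,\qquad U^{\mp1}\hat H_+U^{\pm1}\le C\hat H_+.\tag{13}$$
For $Y=(1-\Pi_{M'})\rho\,\Pi_M$, this implies $\|\hat H_+^{1/2}Y\|\le C+(C/M')\|\hat H_+^{1/2}Y\|$, which is the tail bound. The case $n=0$ follows from $[\rho_1(x),\rho_{-1}(y)]=\rho_0([x,y])$. ∎

We do not yet know that $\operatorname{rank}\Pi_M$ is bounded, so we take limits along an arbitrary non-principal ultrafilter on the lengths. In the ultraproduct of the Hilbert spaces, let $\mathcal V_M$ be the range of $\Pi_M$, and put $\mathcal V=\bigcup_M\mathcal V_M$.

For $n\ne0$, define
$$J_n=\tfrac12\big(\rho_n-[\hat H,\rho_n]/n\big),\qquad \bar J_{-n}=\tfrac12\big(\rho_n+[\hat H,\rho_n]/n\big).$$
By Lemma 6, $J_n$ and $\bar J_n$ lower $\hat H$ by exactly $n$. Hence they are operators on $\mathcal V$, bounded on each $\mathcal V_M$.

**Lemma 7.** *These operators generate a unitary representation of $\hat{\mathfrak g}\oplus\hat{\mathfrak g}$ with equal levels, and $\rho_0=J_0+\bar J_0$. Thus*
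$$\mathcal V=\bigoplus\mathsf L_K(\lambda)\otimes\mathsf L_K(\lambda')\otimes\mathcal M_{K\lambda\lambda'}.\tag{14}$$
*The labels meeting $\mathcal V_M$ lie in a finite set that depends only on $M$.*

*Proof.* Sort the relation $[\rho_n(x),\rho_m(y)]=\rho_{n+m}([x,y])$ by the change of energy. This gives the loop algebra relations for $J$, and for $\bar J$, when $n,m,n+m\ne0$. It also gives $[J_n,\bar J_{-m}]=0$ for $n\ne m$. The case $n=m$ follows by writing $J_n$ as a sum of commutators of other modes.

On the Lie algebra generated by the $J_n$ we have $\operatorname{ad}J_n=\operatorname{ad}\rho_n$. Modulo its centre, this algebra is therefore a quotient of the loop algebra. Being perfect, it is a quotient of the universal central extension $\hat{\mathfrak g}$. The same holds for $\bar J$. The relations with $n+m=0$ then give $K=\bar K$ and $\rho_0=J_0+\bar J_0$.

The energy is bounded below, and $K,J_0,\bar J_0$ are bounded on $\mathcal V_M$ by Lemma 6. The decomposition now follows from the theory of unitary highest weight modules [23]. ∎

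### B. The level does not vanish

**Lemma 8.** *Only levels $K\ge1$ occur in (14).*

*Proof.* Let $T$ be an entry of $T_{V_0}(z_+)$ or of its adjoint, and put $x_+=\log(\delta L)$. We first show that $T$ preserves the closure $\overline{\mathcal V}$.

Fix a node $b$ and put $O_k=\tau_b[k]^\dagger\tau_b[k]$ for integers $|k|\le\log L-A$, with $A$ large. Applying (11) on both edges of the strip and using the Poisson formula gives $\|[O_k,T]\|\le C/(x_+-k)$.

Let $Q_k$ be the spectral projection on $O_k<e^{-\eta/4}$. On the range of $\Pi_M$ we have $O_k\ge e^{-\eta/8}$ by (7). These spectra are separated, so $\|Q_kT\Pi_M\|\le C/(x_+-k)$. An eigenvector killed by all $Q_k$ has $\Delta\le M'=Ce^A$, by Lemmas 3–5. Therefore
$$\|(1-\Pi_{M'})T\Pi_M\|^2\le\sum_k\frac C{(x_+-k)^2}\le\frac C{A+\log\delta}.$$
Letting $A\to\infty$ proves the claim.

By (11), on $\overline{\mathcal V}$ the operator $T$ commutes with $\tau_W(z_-)$ and with the compression of $A(z_-)$. This holds for any value $\delta'$ of the parameter defining $z_-$. Expanding (10) in $\delta'$ shows that $T$ commutes with $\zeta$ and $P_-$. Likewise the compression of $A(z_-)$ commutes with $\zeta$ and $P_+$.

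The average in (12) thus becomes an average over conjugations by $e^{2\pi iuP_-}$, $0\le u\le1$. So $T$ commutes with $A_n(z_-)$. On $\mathcal V$, (12) gives $A_n(z_-)=\delta'\zeta\bar J_{-n}+O(\delta'^2)$. Hence $T$ commutes with every $\bar J_n$, $n\neq0$, in the sense of forms on $\mathcal V$.

Suppose that $\phi\in\mathcal V$ is a unit vector of level zero. Then $T\phi$ is orthogonal to every $\bar J_n\mathcal V$, so it also has level zero. Vectors of level zero are $\mathfrak g$-invariant, because $\rho_0=J_0+\bar J_0$.

Covariance of $T_{V_0}$ and Schur's lemma now give $T_{ij}\phi=\delta_{ij}\phi'$, and $\|\phi'\|=1$ by unitarity. So $\|\tau_{a_0}(z_+)\phi\|=\dim V_0$. But (7) gives $1+O(\delta)$, a contradiction. ∎

## V. The twisted chain

In this section $W=U_0\otimes U_0^*$, where $U_0$ is a product of fundamental modules. Then $\omega_W\in\mathsf Q$, and the chain is isomorphic to $U\otimes U^*$ with $U=U_0^{\otimes L}$. We fix a regular dominant $\mu$ that separates the weights of $V_0$, and put $m_a=(\mu,\omega_a)$.

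### A. The leading eigenvalue

Let $\mathsf k(x)=h/(4\pi\cosh\frac{hx}2)$ be the Poisson kernel of the narrow strip. Its integral is $\frac12$. Consider the TBA equations
$$f_{a,s}=\mathsf k*\log\big(e^{f_{a,s+1}+f_{a,s-1}}+e^{(\mathsf If_s)_a}\big),\qquad s\ge1.\tag{15}$$
The constants $\beta_{a,s}=\log\chi_{a,s}$ solve them with $f_0=0$. The shifted constants $\beta_{a,s-1}$ solve them with $f_0=-\infty$.

By (Y3), $\beta_s=sm+O(\log s)$. Equation (15) then shows that the second differences of $\beta_s$ are exponentially small. Hence $\beta_s-sm$ converges exponentially.

**Lemma 9.** *Let $f,f'$ solve (15), with $f_0\le f_0'$. If $\sup(f_s-f_s')_+$ is finite and $o(s)$, then $f\le f'$.*

*Proof.* Let $d=\mathsf C^{-1}(1,\dots,1)$ and $e_s=\max_a\sup(f_{a,s}-f'_{a,s})_+/d_a$. Since $(\mathsf Id)_a=2d_a-1$, we have $e_s\le\max\big(\frac12(e_{s+1}+e_{s-1}),\vartheta e_s\big)$ for some $\vartheta<1$. So $e_s$ is convex, non-negative and $o(s)$, with $e_0=0$. It therefore vanishes. ∎

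**Lemma 10.** *There is a joint eigenvalue $\tau^0$ of algebraic multiplicity one such that every eigenvalue satisfies $|\tau_{a,s}[x]|\le\tau^0_{a,s}[x]$ for real $x$. We have $|\tau^0_{a,s}|\ge\chi_{a,s-1}$ in the narrow strip, and $f=\log\tau^0$ solves (15).*

*Proof.* For $0\le y\le h/4$ and $u=h\xi/2\pi$, consider the maps on $\operatorname{End}U$
$$X\mapsto\operatorname{Tr}_V\big(e^\mu\,\hat R_{V,U}(u-iy)\,X\,\hat R_{V,U}(\bar u-iy)^\dagger\big),\qquad V=W_{a,s}.$$
By crossing, they are the transfer matrices of $U\otimes U^*$ with imaginary inhomogeneities. At $y=h/4$ they are the $\tau_{a,s}[\xi]$. They commute and obey (1), with a boundary term $\tau_{a,0}$ that is non-negative for real $\xi$.

For real $\xi$ these maps are completely positive. By (Y1) and (Y2), their Kraus operators generate $\operatorname{End}U$, so some finite sum of them is irreducible. By the Perron–Frobenius theorem of [14], this sum has a unique positive semidefinite eigenvector of trace one. That eigenvector is positive definite and algebraically simple.

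It is therefore a joint eigenvector, and for real $\xi$ its eigenvalues $\tau^0_{a,s}$ are the spectral radii. By uniqueness, it depends continuously on $y$.

Call $y$ good if $|\tau^0_{a,s}|/\chi_{a,s}$ is bounded below in the narrow strip, uniformly in $s$. The value $y=0$ is good, since then $X\propto1$ and $\tau^0=\chi$.

The good set is open. Indeed, $R_{V,U}$ is unitary on the real line and has a bounded number of poles, which recede as $s$ grows. Multiplying by a Blaschke product shows that it is bounded in fixed strips, uniformly for large $s$, and so is $\hat R_{V,U}$. Hence the functions $\tau^0_{a,s}/\chi_{a,s}$ are equicontinuous in $y$.

The good set is closed. For good $y$, the Poisson formula gives (15), and Lemma 9 gives $\tau^0_{a,s}\ge\chi_{a,s-1}$ on the real line. By (1), $|\tau^0_{a,s}|\ge\chi_{a,s-1}$ on the edges of the narrow strip, hence inside it. This bound is independent of $y$. Thus $y=h/4$ is good. ∎

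### B. Central charge

**Lemma 11.** *We have $L\log\tau^0_W[0]\to2\pi\gamma$, where $\gamma=\frac r{12}+\frac{|\mu|^2}{4\pi^2}$.*

*Proof.* Since $\tau^0_W[0]\ge1$, expansion (7) applies. Any limit $f(x)$ of $\log\tau^0[x+\log L]$ solves (15) with $\beta_{s-1}\le f_s\le\beta_s$. By (4), its boundary term is
$$f_{a,0}=-\frac{h\theta_a\theta_W}{\sin(\pi/h)}\,e^{-x}.$$
By Lemma 9, $f_s$ increases from $\beta_{s-1}$ at $-\infty$ to $\beta_s$ at $+\infty$.

Moreover $f_{s+1}-f_s\to m$ uniformly as $s\to\infty$. Indeed, limits of translates of $f_s-sm$ are bounded harmonic functions of a random walk on $\mathbb Z\times\mathbb R$, and these are constant by the Choquet–Deny theorem.

Put $Y_s=f_{s+1}+f_{s-1}-\mathsf If_s$ and $\ell_s=\log(1+e^{Y_s})$. Then $f_s=\mathsf G*\ell_s$, where $\mathsf G$ has Fourier transform $(2\cosh\frac{\pi\omega}h-\mathsf I)^{-1}$. Its poles at $\omega=\pm i$ give
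$$\theta\cdot f_1(x)\sim\frac{h\,e^x}{2\pi\sin(\pi/h)}\int e^{-x'}\,\theta\cdot\ell_1(x')\,dx',\qquad x\to-\infty.$$
Comparing with (7), $p_+\to-\mathcal I/4\pi^2$, where $\mathcal I=\int\ell_1\cdot f_0'$.

Let brackets denote the difference of the values at $\pm\infty$. Since $\mathsf G$ is even and symmetric and commutes with $\mathsf I$, for $s\ge1$
$$\int(\ell_s\cdot f_{s+1}'+\ell_{s+1}\cdot f_s')=[\ell_s\cdot f_{s+1}]=[\ell_{s+1}\cdot f_s],\qquad \int\ell_s\cdot\mathsf If_s'=\tfrac12[\ell_s\cdot\mathsf If_s].$$
Use these identities in $\sum_{s\le S}\int\ell_s\cdot Y_s'$. The result is
$$\mathcal I=\sum_{a,\;s\le S}[\mathcal L(Y_{a,s})]+\tfrac12[\ell_S\cdot f_{S+1}]-\int\ell_S\cdot f'_{S+1},$$
where $\mathcal L(Y)=\int_{-\infty}^Y\log(1+e^t)\,dt-\frac Y2\log(1+e^Y)$ increases from $0$ to $\pi^2/6$.

The sum telescopes, because $Y_{s+1}(-\infty)=Y_s(+\infty)$ and $Y_1(-\infty)=-\infty$. It tends to $r\pi^2/6$.

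Also $\ell_S=\mathsf C(f_{S+1}-m)+o(1)$ uniformly, with an exponentially small error at $\pm\infty$. So the last two terms together tend to $\frac12m\cdot\mathsf Cm=\frac12|\mu|^2$. Hence $p_+\to-\gamma/2$, and the same holds for $p_-$. ∎

### C. The gap

**Theorem 12.** *There is $\epsilon>0$ such that, for large $L$, every joint eigenvalue $\tau\ne\tau^0$ satisfies $|\tau_W[0]|\le e^{-2\pi\epsilon/L}\,\tau_W^0[0]$.*

*Proof.* Take a sequence of eigenvalues with $L\log|\tau_W[0]/\tau^0_W[0]|\to0$. We show that $\tau=\tau^0$ for large $L$.

Put $q=\tau/\tau^0$, with $q_{a,0}=1$. For real $\xi$ we have $|q|\le1$ and
$$q_{a,s}^+q_{a,s}^-=(1-n_{a,s})\,q_{a,s+1}q_{a,s-1}+n_{a,s}\prod_{b\sim a}q_{b,s}.\tag{16}$$
Here $n_{a,s}=\prod_{b\sim a}\tau^0_{b,s}/|(\tau^0_{a,s})^+|^2\in(0,1]$, and $n_{a,s}\le Ce^{-cs}$ by (3) and Lemma 10.

*Step 1: the kinks.* Expansion (7) at $\xi=\pm\frac12\log L$ gives $\operatorname{Re}(p_\pm-p_\pm^0)\ge-o(1)$. The sum of these two numbers tends to zero, so each does.

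Pass to a limit of $q[\xi+\log L]$. Then $u_a=-\log|q_{a,1}|$ is non-negative on the real line and is $O(e^{2x})$ at $-\infty$. Subharmonicity and (16) give
$$u_a\ge\mathsf k*\big(-\log|q_{a,1}^+q_{a,1}^-|\big)\ge\mathsf k*\big(-\log(1-n_{a,1}+n_{a,1}e^{-(\mathsf Iu)_a})\big),$$
where $n_{a,1}\to1$ at $-\infty$.

Put $w=e^{-5x/4}\,\theta\cdot u$. For large $A$ we obtain $w\ge\varkappa\,\mathsf p*(w1_{x<-A})$. Here $\mathsf p\propto\mathsf k\,e^{-5x/4}$ is a probability density with negative mean, and $\varkappa$ is close to $\cos\frac\pi h/\cos\frac{5\pi}{4h}>1$.

The random walk with step law $\mathsf p$ stays in $x<-A$ for ever with positive probability. Since $w$ is integrable on this half-line, iterating the inequality forces $w=0$ there.

Therefore $|q_{a,1}^+q_{a,1}^-|=1$ on $\mathbb R$. By (16), $q_{a,1}^+q_{a,1}^-=\prod q_{b,1}$ and $|q_{a,1}|=1$ on $\mathbb R$. By reflection, $(\log q_1)'$ is bounded in the narrow strip. It satisfies $(\log q_1)'=\mathsf k*\mathsf I(\log q_1)'$, so it vanishes. Thus the limit of $q_{a,1}$ at either kink is a constant.

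*Step 2: continuation to the plane.* We now use the coordinate $z$, and let $d(z)$ be the distance to the kinks $\pm z_*$, where $z_*=\frac h{2\pi}\log L$. Define
$$\Theta_a^\uparrow(z)=\tau_a(z)/B_a(z-\tfrac i2)^L,\qquad\Theta_a^\downarrow(z)=\tau_a(z)/B_a(z+\tfrac i2)^L.$$
These are the rational, undressed eigenvalue multiplied by $(\sigma_a^+/\sigma_a^-)^L$ and by $(\bar\sigma_a^+/\bar\sigma_a^-)^L$. They are holomorphic for $\operatorname{Im}z>0$ and $\operatorname{Im}z<-\frac h2$ respectively, and they equal $\chi_{a,1}+O(1/z)$ at infinity.

Fix a large $A$. For $|\operatorname{Re}z|\le z_*-A$, (1) and (7) bound $\tau_a$ up to $\operatorname{Im}z=\frac12$. Consider the contour that follows $\operatorname{Im}z=\frac12$ over this interval, descends vertically at its ends, and continues along the real axis. On it, $\Theta^\uparrow$ is bounded uniformly in $L$, so the same is true above it.

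The mirror statement holds for $\Theta^\downarrow$. In particular $\tau_a$, $\Theta^\uparrow_a$ and $\Theta^\downarrow_a$ are bounded in the half-planes $|\operatorname{Re}z|\ge z_*-A$.

We claim that the jump
$$j(x)=\Theta_a^\uparrow(x+i)-\Theta_a^\downarrow(x-i-\tfrac{ih}2)$$
is $O(1/(1+d(x)))$. Outside the kinks, this follows from Cauchy's estimate and $B_a^L=1+O(e^{-cd})$. Between the kinks, (1) gives
$$\tau_{a,2}=(\Theta_a^\uparrow)^+\tau_a^--B_a^{-L}\prod_{b\sim a}\tau_b=(\Theta_a^\downarrow)^-\tau_a^+-B_a^{-L}\prod_{b\sim a}\tau_b .$$
So $\tau_{a,2}/\zeta_a$ is bounded for $-\frac h2-\frac14\le\operatorname{Im}z\le\frac14$. Up to $O(e^{-cd})$, it agrees with $(\Theta^\uparrow_a)^+$ for $\frac18\le\operatorname{Im}z\le\frac14$, and with $(\Theta_a^\downarrow)^-$ in the mirror band. Glue the three functions. The Cauchy–Pompeiu formula on a disc of radius $d/2$ proves the claim.

The Cauchy integral of $j$ recovers both $\Theta^\uparrow_a-\chi_{a,1}$ and $\Theta_a^\downarrow-\chi_{a,1}$. Hence
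$$\Theta_a^{\uparrow},\ \Theta_a^\downarrow=\chi_{a,1}+O(d^{-1/2})\quad\text{for }\operatorname{Im}z\ge2\text{ and }\operatorname{Im}z\le-\tfrac h2-2\text{ respectively.}\tag{17}$$

*Step 3: fixed $s$.* Step 2 applies to both $\tau$ and $\tau^0$. Far outside the kinks it gives $\tau_a\to\chi_{a,1}$, so $\tau_{a,s}\to\chi_{a,s}$ by (1).

The constants in Step 1 are therefore $1$, and $\zeta_a=\zeta_a^0=1$. By (1), $q_{a,s}\to1$ at the kinks for every $s$.

Deep in the bulk, $\tau_{a,1}\to1$ and $\tau_{a,2}\to\chi_{a,1}$, so $\tau_{a,s}\to\chi_{a,s-1}$. Solving (1) for $\tau^\pm_{a,s}$ extends this last convergence to the wedge
$$-\tfrac h2-\tfrac{s-1}2<\operatorname{Im}z<\tfrac{s-1}2.$$

Every sequence of points has a subsequence of one of these three kinds. So, for each $s$, $q_{a,s}\to1$ uniformly in the narrow strip.

*Step 4: large $s$.* We use the solution of the T-system by generalised minors [15], which is the matrix form of the formula for T-functions in [2]. Write $\langle\cdot\rangle_a$ for the highest-weight matrix element in the $a$-th fundamental representation of $\mathfrak g$. Let $\epsilon_a\in\{0,1\}$ be a bipartition of the diagram.

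The Steinberg section $\Sigma$ of the corresponding Coxeter element has coordinates $\langle\cdot\rangle_a$. For $\mathsf A_j\in\Sigma$, the quantities $\langle\mathsf A_j\cdots\mathsf A_{j+s-1}\rangle_a$ solve the T-system with boundary value $1$.

Take $z_0$ with $|\operatorname{Im}z_0|\le\frac12$. We may assume $\operatorname{Re}z_0\ne0$, as the resulting bounds extend by continuity. Put $z_a^j=z_0+i(j+\epsilon_a/2)$. Define $\mathsf A_j\in\Sigma$ and torus elements $\mathsf d_j$ by
$$\langle\mathsf A_j\rangle_a=\Theta^\uparrow_a(z_a^j+\tfrac i2),\qquad\langle\mathsf d_j\rangle_a=B_a(z_a^j)^L.$$
The relation $B_a^+B_a^-=\prod B_b$ says that consecutive $\mathsf d_j$ are conjugate by the Coxeter element. Hence $\mathsf A'_j=\mathsf d_j\mathsf A_j\mathsf d_{j+1}^{-1}$ lies in $\Sigma$, and its coordinates are values of $\Theta^\downarrow$. For $j\le-n$ and $j+s\ge n$,
$$\tau_{a,s}(z_a^j+\tfrac{is}2)=\langle\mathsf A'_j\cdots\mathsf A'_{-n-1}\,\mathsf M\,\mathsf A_n\cdots\mathsf A_{j+s-1}\rangle_a,\qquad\mathsf M=\mathsf d_{-n}\mathsf A_{-n}\cdots\mathsf A_{n-1}.\tag{18}$$
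Fix a large $n$. By (17), the factor with index $k$ outside $\mathsf M$ is $\mathsf A+O(|k|^{-1/2})$, where $\langle\mathsf A^s\rangle_a=\chi_{a,s}$.

By Weyl's formula, $\chi_{a_0,s}$ is a combination of $\dim V_0$ distinct exponentials in $s$ with non-zero coefficients. So $\mathsf A$ has the same spectrum as $e^\mu$ on $V_0$, and the highest vector and covector are cyclic for it.

Up to a central factor, $\mathsf A$ is then conjugate to $e^{\mu'}$ with $\mu'$ dominant and $|\mu'|=|\mu|$. The bound $\chi_{a,s}\ge e^{sm_a}$ gives $(\mu'-\mu,\omega_a)\ge0$ for all $a$, which forces $\mu'=\mu$. Thus $e^{m_a}$ is a simple dominant eigenvalue of $\mathsf A$ in the $a$-th fundamental representation, and it contributes to $\langle\mathsf A^s\rangle_a$.

The element $\mathsf M$ is bounded uniformly in $L$ and $z_0$. In the half-planes of Step 2, its factors are bounded. Deep in the bulk, cyclicity and (18) express its matrix on $V_0$, in well-conditioned bases, through finitely many values of $\tau_{a_0,s}$ in the wedge. These are bounded by Step 3.

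By the invariant cone argument for products of matrices close to $\mathsf A$, the product $\mathsf A_n\cdots\mathsf A_{k-1}$ maps the highest vector to $\alpha_k(e+O(e^{-ck}))$. Here $e$ is a unit vector and $\alpha_{k+1}/\alpha_k=e^{m_a}(1+O(k^{-1/2}))$. The product on the left of $\mathsf M$ behaves in the same way, with a covector $e'$.

So in the narrow strip, $\tau_{a,s}$ is the product of the two scalars and $\langle e'|\mathsf M|e\rangle+O(e^{-cs})$. Apply Step 3 at $s=S,S+1$, with $S$ large and fixed. It gives $|\langle e'|\mathsf M|e\rangle|\ge e^{-C\sqrt S}$, which dominates the error. Consequently
$$\tau_{a,s+2}/\tau_{a,s}=e^{2m_a}\big(1+O(s^{-1/2})\big)\qquad\text{for }s\ge S.$$

The same holds for $\tau^0$. So $\varphi_{a,s}=\log q_{a,s}$, normalised to vanish at $+\infty$, is holomorphic in the narrow strip. It satisfies $\sup|\varphi_{a,s}|\le C\sqrt s$, and $\sup|\varphi_{a,s}|\to0$ as $L\to\infty$ for each $s$.

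*Step 5: uniqueness.* Put $e_s=\max_a\sup_{\mathbb R}|\varphi_{a,s}|/d_a$ and $e_*=\sup_se_s/s$. Insert (16) in $\varphi=\mathsf k*(\varphi^++\varphi^-)$ and linearise.

The error is $O(n_{a,s}|F|^2e^{2|F|})$, where $F=(\mathsf I\varphi_s)_a-\varphi_{a,s+1}-\varphi_{a,s-1}$. It is at most $s\,\delta_s\,e_*$, with $\sum_ss\,\delta_s\to0$ as $L\to\infty$ by dominated convergence. As in Lemma 9,
$$e_s\le\tfrac12(e_{s+1}+e_{s-1})+Cs\,\delta_se_*.$$
Since $e_0=0$ and $e_s=o(s)$, we get $e_s\le2Ce_*\sum_t\min(s,t)\,t\,\delta_t=o(1)\,s\,e_*$. Hence $e_*=0$ for large $L$. ∎

## VI. Counting the states

### A. Two consequences of the current algebra

We return to the untwisted chain with general $W$. Let $c_K=K\dim\mathfrak g/(K+h)$. For fixed real $\mu$ and $t\to0$, the Kac–Peterson formula [23] gives
$$\operatorname{Tr}_{\mathsf L_K(\lambda)}e^{-2\pi t(L_0-c_K/24)+J_0(\mu)}=S_{\lambda}\exp\Big(\frac\pi t\Big(\frac{c_K}{12}+\frac{K|\mu|^2}{4\pi^2}\Big)\Big)\big(1+O(e^{-c/t})\big).\tag{19}$$
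Here $S_\lambda>0$. At level one, $c_1=r$ and $S_\lambda=|\mathsf P/\mathsf Q|^{-1/2}$. For $K>1$ we have $c_K>r$.

**Lemma 13.** *For every $M$ there is $c_M>0$ such that, for each $t\in(0,1]$ and all large $L$,*
$$\operatorname{Tr}e^{-2\pi t\tilde\Delta+\rho_0(\mu)}\ge c_M\,e^{2\pi\gamma/t}\operatorname{rank}\Pi_M.$$

*Proof.* Work along an ultrafilter on which $\Pi_M\ne0$, and put $\operatorname{tr}=\lim\operatorname{Tr}/\operatorname{rank}\Pi_M$. If $\operatorname{tr}\Pi_{M'}=\infty$ for some $M'$, there is nothing to prove.

Otherwise, $\operatorname{tr}$ is a finite positive trace on polynomials in the currents multiplied by continuous compactly supported functions of $\hat H$. On bounded energies, such polynomials realise the matrix units of each $\mathsf L_K(\lambda)\otimes\mathsf L_K(\lambda')$. So $\operatorname{tr}$ is the product of the ordinary trace on this factor and a measure on the energies of primary vectors.

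Since $\operatorname{tr}\Pi_M=1$ and $\hat H\ge-C$, primary vectors of energy at most $M+1$ have mass at least $c_M$. They carry finitely many labels, all with $K\ge1$ by Lemma 8. Summing over their descendants with (19) gives the claim. ∎

**Lemma 14.** *Suppose that, for one real $\mu$ (possibly zero),*
$$\operatorname{Tr}_{\mathcal V}e^{-2\pi t\hat H+\rho_0(\mu)}=e^{2\pi\gamma/t}\big(1+O(e^{-c/t})\big)\qquad\text{as }t\to0.\tag{20}$$
*Then $\mathcal V\cong\mathcal H_\nu$ and $\hat H=L_0+\bar L_0-r/12$.*

*Proof.* The spectrum is now discrete. So $\mathcal V$ is a sum of irreducible modules, on which $\hat H=L_0+\bar L_0-c_K/12+\delta_i$ with real $\delta_i$. All terms in (20) are positive. Hence (19) and Lemma 8 force $K=1$ and
$$\sum_ie^{-2\pi t\delta_i}=|\mathsf P/\mathsf Q|+O(e^{-c/t}).$$
There are therefore exactly $|\mathsf P/\mathsf Q|$ summands. The coefficient of $t^2$ gives $\sum\delta_i^2=0$. Each summand has $\lambda+\lambda'\equiv\nu$, because $\rho_0=J_0+\bar J_0$.

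It remains to show that every class $\lambda$ occurs. For $\omega\in\mathsf P$, take the Lieb–Schultz–Mattis twist [24] $U=\exp(2\pi i\sum_j\frac jL\omega_j)$. Since $e^{2\pi i\omega}$ is a scalar on $W$, the second bound in (13) holds for $U$. So $U^{\pm1}$ act on $\overline{\mathcal V}$ and preserve the form domain of $\hat H$. Also $U^{-1}\rho_n(e_\alpha)U=\rho_{n+(\alpha,\omega)}(e_\alpha)$.

For $\phi$ in the form domain, the Sugawara formula gives $\sum_{n>0}(\|J_n\phi\|^2+\|\bar J_n\phi\|^2)<\infty$. Hence, along a sequence $n\to\infty$,
$$\|\rho_{-n}(e_\alpha)\phi\|^2-n\|\phi\|^2\to-\langle\phi,J_0(\alpha)\phi\rangle.$$
For $\phi\in\mathcal V$, equality holds for all large $n$. Comparing $\phi\in\mathcal V$ with $U\phi$ gives $U^{-1}J_0(\alpha)U=J_0(\alpha)+(\alpha,\omega)$. So $U$ shifts the class $\lambda$ by $\omega$, and each class occurs exactly once. ∎

### B. Proof of Theorem 1

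Let $V,W$ be products of fundamental modules, at least one of them with highest weight in $\mathsf Q$. By (Y1) and unitarity, $\hat R_{V,W}[0]$ is the flip of $\hat R_{W,V}[0]^\dagger$. Reading the vertex model on a torus by rows and by columns gives
$$\operatorname{Tr}_{W^{\otimes N}}\big(e^{\rho_0(\mu)}\,\tau_V[0]^L\big)=\overline{\operatorname{Tr}_{V^{\otimes L}}\tau_W[0]^N}.\tag{21}$$
The transfer matrix is untwisted on the left and has twist $e^\mu$ on the right.

*The case $W=U_0\otimes U_0^*$.* Take $V=W$ and $\mu$ as in Section V. The untwisted operator $\tau_W[0]=\tau_{U_0}[0]^\dagger\tau_{U_0}[0]$ is non-negative. Let $Z_L=\operatorname{Tr}e^{-2\pi\tilde\Delta}$ on the untwisted chain of length $L$. We first prove that $Z_L$ is bounded.

Spreading the twist evenly over the bonds makes $\hat H(\mu)$ similar to an operator with Hermitian part $\hat H+O(1)$. Schur triangularisation and Jensen's inequality then bound sums over its eigenvalues by traces of $\hat H$. With (9), for a large fixed $T_0\ge2$,
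$$\sum_{\rm twisted}|\tau_W[0]|^{T_0L}\le C\sum_{\rm twisted}e^{-cT_0\operatorname{Re}\Delta}\le C\operatorname{Tr}e^{-cT_0\hat H}\le C(1+Z_L).$$
In the last step, states with $\tilde\Delta>L$ contribute at most $C(\dim W)^Le^{-cT_0L}$.

Take $t\le1/T_0$ and $L=\lfloor tN\rfloor$. Equation (21), Lemma 11 and Theorem 12 give, as $N\to\infty$,
$$\operatorname{Tr}_{W^{\otimes N}}e^{-2\pi(L/N)\tilde\Delta+\rho_0(\mu)}=e^{2\pi\gamma/t+o(1)}\Big(1+O\big(e^{-2\pi\epsilon/t}(1+Z_L)\big)\Big).\tag{22}$$

Put $Z_N^*=1+\max_{L\le N}Z_L$. Dropping $e^{\rho_0(\mu)}$ can only decrease the trace. So (22) at $t=1/T_0$ gives $\operatorname{Tr}e^{-\pi\tilde\Delta}\le CZ_N^*$. For a large fixed $M$, it follows that
$$Z_N\le C\operatorname{rank}\Pi_M+\tfrac14Z_N^*.$$
Lemma 13 and (22) give $\operatorname{rank}\Pi_M\le C_M(1+e^{-2\pi\epsilon/t}Z_N^*)$. Choosing $t$ small, we find $Z_N\le C+\frac12Z_N^*$ for all large $N$. Hence $Z_N$ is bounded.

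We can now pass to the limit in (22), using the same formula at $t/2$ to control high energies. This gives (20). By Lemma 14, the limit along every ultrafilter is $\mathcal H_0$, which proves the theorem in this case.

*General $W$.* Use (21) with $V=W\otimes W^*$, $\mu=0$ and $L=\lfloor tN/2\rfloor$. Its left side is $\operatorname{Tr}e^{-2\pi(2L/N)\tilde\Delta}$.

The terms on the right have modulus $e^{-2\pi(N/2L)\tilde\Delta}$, where $\tilde\Delta$ now refers to the $V$-chain. We have just shown that this chain has a simple lowest level tending to $-r/12$, a gap above it, and bounded $Z_L$. Taking absolute values and $N\to\infty$ gives (20) with $\mu=0$. Lemma 14 again identifies the limit along every ultrafilter. ∎

## VII. Conclusions

We have identified the whole low-energy spectrum of the chains with fundamental sites, including its $\mathfrak g$-content and the action of the spin density. For $\mathfrak{so}_{2r}$, this covers the homogeneous vector, spinor and tensor chains that were solved at small length in [1]. The argument neither uses nor proves the completeness conjecture of [1].

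Two ingredients supplied what the T-system in the strip leaves open. The RTT relation produced the currents, and the rationality of the eigenvalues excluded additional states.

We have not treated $\mathfrak e_8$, which has no minuscule representation, nor rank one, nor sites $W_{a,k}$ with $k>1$, where level $k$ is expected. The proof gives no rate of convergence. The expected corrections are logarithmic in $L$.

## Appendix A: Technical details

*Proof of Lemma 2.* With deformation parameter $i$, the rule $J(x)^\dagger=J(x^\dagger)$ extends the compact conjugation of $\mathfrak g$ to an anti-involution of the Yangian that is compatible with the coproduct. The module $V_0$ is unitary for it. We propagate unitarity by the usual complementary series argument.

Let $V=W_{a,s}$ be unitary. Then $PR_{V,V}(2iy)$ is an invariant Hermitian form on $V(iy)\otimes V(-iy)$. It is the identity at $y=0$. By (Y2) it is non-degenerate, hence positive, for $0\le y<\frac12$. At $y=\frac12$, the layers of its Jantzen filtration inherit positive definite forms. So both composition factors in (Y3) are unitary.

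Hermitian duality preserves $\mathfrak g$-characters and tensor products, and Drinfeld polynomials are multiplicative. Hence each $W_{b,s}$ with $b\sim a$ has an invariant Hermitian form. So does $W_{a,s+1}$, provided that $W_{a,s-1}$ has one. A tensor product of forms is definite only if each factor is definite.

Induction along the diagram, and then in $s$, makes every $W_{a,s}$ unitary. For real $z$, $PR(z)$ intertwines irreducible unitary modules and preserves the highest vector. It is therefore unitary.

We turn to the poles. The module $W_{a,s}$ is the top subquotient of a product of fundamental modules. By (Y4) and (Y2), $R=R_{W_{a,s},W_{b,1}}$ can have poles only at $-\frac i2(s+n)$ with $0<n<h$. By unitarity, $R^{-1}$ has poles of the same orders at the conjugate points.

For $s\ge h$, the crossed R-matrix in (Y4) is regular at $z=\frac i2(s+n)$, and the scalar factor there vanishes to order $c_{ab}(n)$. This proves the bound for such $s$.

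For smaller $s$, extend the string of Drinfeld roots of $W_{a,s}(z)$ downwards to length $h$. Call the resulting module $V_1$, and let $V_2$ be the module of the added roots. Then $V_1$ embeds in a tensor product of $W_{a,s}(z)$ and $V_2$. By adjunction, $W_{a,s}(z)$ is a quotient of a tensor product of $V_1$ and the dual of $V_2$ whose roots lie a further $h/2$ lower.

The sum of the pole orders of $R$ and $R^{-1}$ at a point does not depend on normalisation. It is subadditive in tensor products and does not increase in subquotients. At $z=-\frac i2(s+n)$, it is at most $c_{ab}(n)$ for $V_1$. It is zero for the dual of $V_2$, whose roots are too far away. The bound follows. ∎
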